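\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}
\newenvironment{pf}{\noindent{\bf Proof:}}{\qed\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Immersed Spheres of Constant Mean Curvature in 3-Manifolds}
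\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed Riemannian 3-manifold of non-negative scalar curvature contains an immersed 2-sphere of constant mean curvature $H$, free of branch points, for every $H>0$. For an arbitrary metric on a closed 3-manifold with $\pi_3\neq0$, the same holds for almost every $H>0$. In particular, the conjecture of Rosenberg and Smith is true for immersions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian 3-manifold with scalar curvature $R_g$, and let
$$F:S^2\to M$$
be an immersion, with second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. The equation $H=const$ is elliptic and variational, but the class of immersions is not closed under the limits that occur in solving it. The general existence theorems therefore produce only branched immersions. For minimizers, branch points are ruled out by the work of Osserman \cite{O} and Gulliver \cite{Gu}. However, spheres of constant mean curvature are usually saddle points.

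\medskip

{\it Question}. Given $(M,g)$ and $H>0$, is there an immersion $S^2\to M$ of constant mean curvature $H$?

\medskip

Rosenberg and Smith \cite{RS} conjectured that there is even an embedding, for every $H$, when $M=S^3$ and $g$ has positive sectional curvature. Embeddedness fails in certain Berger spheres, cf.~\cite{To}, \cite{MMPR}, so what remains of their conjecture is the question above. Our main result is the following.

\begin{theorem}\label{main}
Suppose $\pi_3(M)\ne0$. Then there is a smooth immersion $F:S^2\to M$ of constant mean curvature $H$ and Morse index at most one

{\rm(i)} for almost every $H>0$, and

{\rm(ii)} for every $H>0$ such that $R_g+\frac32H^2>0$ on $M$. In this case
\begin{equation}\label{areabd}
\area(F)\le\frac{24\pi}{\min R_g+\frac32H^2}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
A closed Riemannian $3$-manifold with $R_g\ge0$ contains an immersed sphere of constant mean curvature $H$ for every $H>0$.
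\end{corollary}

The index is that of the Jacobi operator, with no volume constraint. Geodesic spheres in the round $S^3$ give equality in \eqref{areabd}.

The closest earlier result is due to Cheng and Zhou \cite{CZ}. When $\pi_3(M)\neq0$, they obtain {\it branched} spheres for almost every $H$, and for every $H$ with $\Ric_g>-\frac12H^2g$. In \cite[Remark 5.4]{CZ} they note that the scalar curvature condition would suffice for their area estimate in the absence of branch points, and they raise the problem of excluding branch points or bounding their total order; see also \cite[\S1.1]{SS}. The later extensions to higher codimension \cite{GZ} and to higher genus \cite{GL} also give branched surfaces. Unbranched spheres were known for large $H$ \cite{Ye}, \cite{PX}, for homogeneous metrics \cite{MMPR}, and for nearly round metrics and small $H$ \cite{SS}. The surfaces of Zhou and Zhu \cite{ZZ} exist for all $H$ and are unbranched, but their topology is not controlled. To our knowledge, part (ii) is new even for branched immersions.

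The plan of the proof comes from Anderson's paper \cite{An} on spheres in $\bR^3$ with prescribed conformal class and mean curvature. There the immersions are completed by the branched immersions, which are stratified by branching order and studied by Fredholm theory. An area bound gives a bound on total curvature through the Gauss equation, and a sequence of immersions can then become branched only by blowing down a complete minimal surface such as Enneper's. We use this scheme, though none of the results of \cite{An}. The additional point is that a mountain pass cannot reach the branched strata.

In Section 2 we show that, for a generic mean curvature function on $M$, branch points which do not come from a covering are simple and occur in pairs. We also construct an area-decreasing deformation of Enneper's surface. In Section 3 we show that two such branch points allow one to go around a mountain pass, which proves existence for generic data. In Section 4 we pass to the limit. The only degeneration that has to be excluded is a single Enneper blow-down, and we exclude it by joining the two descending directions of Enneper's surface below the critical level. Non-constant mean curvature and aspherical manifolds are discussed in Section 5.

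\section{Preliminary Material}

We pass to a double cover if necessary, so that $M$ is oriented, and embed $M$ isometrically in $\bR^n$. Throughout, $h$ is a smooth positive function on $M$. Subsequences are taken without relabeling.

\medskip

{\it Definition}. An {\it $h$-surface} is a non-constant smooth weakly conformal map $F$ from a connected Riemann surface to $M$ such that, in a local coordinate $z=x+iy$,
\begin{equation}\label{eq}
\nabla_xF_x+\nabla_yF_y=-h(F)\,F_x\times F_y.
\end{equation}
It is an {\it $h$-sphere} if the domain is $S^2$.

\medskip

The Hopf differential of a solution of \eqref{eq} is holomorphic, so conformality is automatic on $S^2$. Weak $W^{1,2}$ solutions are smooth, and solutions of small energy satisfy uniform interior estimates \cite{Ri}. In particular, isolated singularities of finite energy are removable.

Near any point one has $F_z=z^kG$, with $G$ smooth, $G(0)\neq0$ and $G\cdot G=0$. The point is a branch point of order $k$ if $k\ge1$, and is {\it simple} if $k=1$. The unit normal $N$ is smooth across branch points. The index of $F$ is the index of the form
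\begin{equation}\label{Q}
\int|df|^2-qf^2,\qquad q=|A|^2+\Ric(N,N)+N(h),
\end{equation}
on compactly supported functions, and $F$ is {\it stable} if the index is zero. Here $q$ times the area form is smooth. Since points have zero capacity, the index does not change if $f$ is required to vanish near a given finite set.

We recall the local description of a branch point of order $k=d-1$ from \cite{Gu}, \cite{GOR}. There are coordinates $(w,t)\in\bC\times\bR$ on $M$, orthonormal at the origin, and, after multiplying $z$ by a constant, a $C^1$ coordinate $\z=z+o(|z|)$, smooth for $z\neq0$, such that
\begin{equation}\label{nf}
F=(\z^d,f(\z)),\qquad f=O(|\z|^{d+1}),\qquad df=O(|\z|^d).
\end{equation}
For each $d$-th root of unity $\omega$, either $f(\omega\z)\equiv f(\z)$ or
\begin{equation}\label{hw}
f(\omega\z)-f(\z)=\Re(\beta\z^m)+o(|\z|^m),\qquad \beta\ne0,\quad m>d,
\end{equation}
and this expansion may be differentiated once. The branch point is {\it false} if the first alternative holds for all $\omega$, and {\it true} otherwise. It is false exactly when a neighborhood is mapped into an embedded surface; $F$ is then locally an embedding composed with a holomorphic map.

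\begin{lemma}\label{parity}
The total branching order of an $h$-sphere is even. If a conformal branched immersion is a $C^1$ limit of immersions, conformal with respect to a convergent sequence of metrics on the target, then each of its branch points has even order.
\end{lemma}

\begin{pf}
In an orthonormal framing of $TM$, $F_z$ takes values, away from branch points, in the punctured null cone of $\bC^3$. This is $(\bC^2\setminus0)/\pm1$, and the loop $z^kG$ around $z=0$ is contractible in it exactly when $k$ is even. Both claims follow, since $F_z$ vanishes to order two at $z=\infty$ when that point is regular.
\end{pf}

Call two regular points of $h$-surfaces {\it equivalent} if they have arbitrarily small neighborhoods with the same image. An $h$-sphere is {\it prime} if no two distinct regular points are equivalent. All branch points of a prime sphere are true. The next lemma is essentially contained in \cite{GOR}.

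\begin{lemma}\label{factor}
Every $h$-sphere has the form $F=F^0\circ\phi$, with $F^0$ prime and $\phi:S^2\to S^2$ holomorphic. Any $h$-surface having a point equivalent to a point of $F^0$ has the form $F^0\circ\psi$ with $\psi$ holomorphic, and its true branch points are the preimages of the branch points of $F^0$. Moreover, $F^0$ embeds some open set $O\neq\emptyset$ with $(F^0)^{-1}(F^0(O))=O$.
\end{lemma}

\begin{pf}
Since $h>0$, equivalent points have the same normal. By unique continuation for graphs of mean curvature $h$, equivalence is a closed relation on regular points. Let $Z\subset M$ be the image of the branch points of $F$. Off the finite set $F^{-1}(Z)$, $F$ is a proper immersion into $M\setminus Z$, so the quotient map of the relation is a finite holomorphic covering. Filling in the punctures gives $\phi$ and $F^0$, and the quotient is a sphere by the Riemann--Hurwitz formula.

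On the second surface, remove the branch points and the discrete preimage of $Z$. Among the remaining points, those equivalent to a point of $F^0$ form an open and closed set. This defines $\psi$, which extends over the removed points because $F^0$ is finite-to-one. The claim on true branch points holds because $\psi$ is open. Finally, a sheet of $F^0$ through a point outside $Z$ meets each of the finitely many other sheets through that point in a closed nowhere dense set. This gives $O$.
\end{pf}

\begin{lemma}\label{closed}
Suppose stable $h$-surfaces $F_j$ without true branch points converge smoothly on a disc to an $h$-surface $F$. Then $F$ has no true branch points.
\end{lemma}

\begin{pf}
Given $p$, choose a small disc $U$ about $p$ and a ball $B$ about $F(p)$ whose closure misses $F(\partial U)$. Let $U_j$ be the component of $F_j^{-1}(B)$ containing $p$. Each point of $U_j$ determines a germ of an embedded surface. Identifying points with the same germ gives, as above, a finite branched covering $U_j\to\Sigma_j$, where $\Sigma_j$ is properly immersed in $B$. Test functions lift, so $\Sigma_j$ is stable.

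Complete two-sided stable minimal surfaces in $\bR^3$ are planes \cite{FS}, so the usual blow-up argument bounds the second fundamental form of $\Sigma_j$ uniformly near $F(p)$. Hence $F_j$ maps a fixed neighborhood of $p$ into a single graph with uniform estimates, and so does $F$.
\end{pf}

We now show that the strata with a branch point of order at least two are generically empty. No such statement should be expected for simple branch points; compare the index theorem of B\"ohme and Tromba \cite{BT}. Let $\cY$ be a separable Banach space which is continuously and densely included in the smooth vector fields on $M$, for instance one of Floer's spaces $C_\e$. For $Y\in\cY$ near $0$, put $h_Y=h+\dv Y>0$.

\begin{proposition}\label{generic}
For a residual set of $Y$ near $0$ and all $\lambda>0$, every branch point of a prime $(h_Y/\lambda)$-sphere is simple.
\end{proposition}

\begin{pf}
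Consider triples $(F,\lambda,Y)$, where $F$ lies in the submanifold of $W^{4,2}(S^2,M)$ on which $dF(0)=0$ and $d^2F(0)=0$. Equation \eqref{eq} for $h_Y/\lambda$ defines a smooth section $\mathcal E$ of a Banach bundle, whose linearization in $(F,\lambda)$ is Fredholm. Let $Z_l$ be the set of zeros with $F$ a prime sphere at which the full linearization $D\mathcal E$ has corank $l$.

Near a point of $Z_l$, compose $\mathcal E$ with a projection onto the range of $D\mathcal E$ at that point. The zero set is a manifold $W$ which contains the nearby part of $Z_l$, and $TW=\ker D\mathcal E$ along $Z_l$. The projection $W\to\cY$ is Fredholm, and countably many such $W$ cover $\bigcup Z_l$. By the Sard--Smale theorem, it suffices to show that $\ker D\mathcal E\to\cY$ is not onto at any point of $Z_l$.

Let $(X,\dot\lambda,\dot Y)\in\ker D\mathcal E$ and $f=\langle X,N\rangle$. The variation of the Hopf differential is holomorphic and so vanishes. The normal part of the linearized equation is then the usual linearization of the mean curvature:
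\begin{equation}\label{jac}
Lf=\rho\,\big(\lambda^{-2}\dot\lambda\,h_Y-\lambda^{-1}\dv\dot Y\big)\circ F,\qquad L=\Delta_0+\rho q,
\end{equation}
where $F^*g=\rho g_0$ and $g_0$ is round. Since $X=X(0)+O(|z|^3)$, the 2-jet of $f$ at $0$ lies in the space of 2-jets of the functions $\langle e,N\rangle$, $e\in T_{F(0)}M$. The distributions of order at most two, supported at $0$, which annihilate these jets form a space $\mathcal T$ of dimension at least $6-3=3$.

As $L$ has index zero, the distributions $\Gamma$ with $L\Gamma\in\mathcal T$ also form a space of dimension at least $3$. Each of them annihilates $Lf$, and only multiples of $\delta_0$ among them can be supported at $0$. Hence we can choose such a $\Gamma$, not supported at $0$, with $\Gamma(\rho\,h_Y\circ F)=0$. By \eqref{jac},
$$\Gamma\big(\rho\,(\dv\dot Y)\circ F\big)=0.$$
By unique continuation, $\Gamma$ is a smooth function, not identically zero, on the set $O$ of Lemma \ref{factor}. Every function in $C_c^\infty(O)$ has the form $(\dv\dot Y)\circ F$ with $\dot Y$ smooth: extend it to $M$ and adjust its integral away from $F(S^2)$. By density, the displayed condition is non-trivial on $\cY$.
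\end{pf}

Next we set up the variational problem. Let $\cM$ be the universal cover of the component of the constant maps in $C^0\cap W^{1,2}(S^2,M)$, based at a constant map. For $v\in\cM$, let $V(v)$ be the integral of $h\,dvol$ over a homotopy representing $v$, and put
$$\cA(v)=\area(v)-V(v).$$
We also let the conformal structure vary. Let $\cX$ be the space of pairs $x=(v,\mu)$, where $\mu$ is a Beltrami coefficient on $S^2$ with $\|\mu\|_\infty<1$. Let $D(x)=\frac12\int|dv|^2_\mu$ be the Dirichlet integral, and put
$$E(x)=D(x)-V(v)\ge\cA(v).$$
Equality holds when $v$ is conformal with respect to $\mu$. By the measurable Riemann mapping theorem, any given point may be written as $(v,0)$. At such a point we give $\eta=(\xi,\nu)$ the conformally invariant norm $\|\xi\|_\infty+\|d\xi\|_2+\|\nu\|_\infty$. This makes $\cX$ a complete Finsler manifold, on which $E$ is smooth.

Let $\Pi$ be the nearest point projection to $M$, smooth on the $5\rho_0$-neighborhood of $M$, and write
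$$(v,\mu)\oplus(\xi,\nu)=(\Pi(v+\xi),\mu+\nu),\qquad \xi:S^2\to\bR^n.$$
Let $\cN(v)$ be the set of maps at uniform distance less than $\rho_0$ from $v$, lifted to $\cM$ by the projected linear homotopy. A path is {\it supported in} $U\subset S^2$ if neither $v$ nor $\mu$ changes outside $U$. We will use three elementary facts.

\medskip

(a) {\it If two points of $\{E<c\}$ have their maps joined in $\{\cA<c\}$, then they are joined in $\{E<c\}$, over the same path of maps.} Indeed $\inf_\mu D(v,\mu)=\area(v)$, and $D(v,\cdot)$ is convex along pointwise hyperbolic geodesics. So the open set $\{E<c\}$ projects onto $\{\cA<c\}$ with path-connected fibers.

(b) {\it Suppose $x_j=(v_j,\mu_j)$, with $v_j\to F$ in $W^{1,2}(U)$ and $\|\mu_j\|_\infty\to0$. For $\eta=(\xi,\nu)$ supported in $U$, with $|\xi|\le\rho_0$ and $\|\nu\|_\infty<1$,}
$$E(x_j\oplus\eta)-E(x_j)\to E((F,0)\oplus\eta)-E(F,0).$$
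{\it The convergence is uniform on compact sets of $\eta$, and holds with derivatives on smooth curves.} The reason is that the left side is the integral of a quadratic form in $(dv_j,d\xi)$, with coefficients that are bounded smooth functions of $(v_j,\xi,\mu_j,\nu)$. Uniform convergence of $v_j$ is not needed. For the same reason, the first two derivatives of $\eta\mapsto E((v,0)\oplus\eta)$ near $0$ are bounded in terms of the Dirichlet integral of $v$ over $U$.

(c) {\it There are $a_0,C>0$ with the following property. Let $U$ be a disc or $S^2$. If a path $v_s$ is supported in $U$ and $\area(v_s|_U)\le a\le a_0$ for all $s$, then $|V(v_1)-V(v_0)|\le Ca^{3/2}$.} By approximation we may take the path to be smooth. By the isoperimetric inequality, the cycle $v_s-v_0$ bounds an integral current of mass $O(a^{3/2})$. This differs from the current swept out by the path by an integer multiple of $M$, and the integer is zero by continuity in $s$.

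\medskip

We now describe Osserman's cut-and-paste construction \cite{O}, in a form which can be iterated. In the coordinates \eqref{nf}, fix small $r,\theta>0$, and let $U_r=\{|\z|<r\}$ and $B=\{|w|<r^d\}$.

\medskip

{\it Definition}. A {\it $d$-sheeted graph} is a branched covering $\pi:\Sigma\to B$ by a disc, identified with $\z\mapsto\z^d$ over $\{|w|>\theta r^d\}$, together with a height function $t\in C^0\cap W^{1,2}(\Sigma)$.

\medskip

Attaching $\{|\z|\ge r\}$ to $\Sigma$ gives a copy of $\bC$, with a unique holomorphic coordinate $\tau=\z+O(1/\z)$, in which $\pi$ is a monic polynomial. For $\theta$ small, $\tau$ is $C^1$ close to $\z$ on $r/2\le|\z|\le r$. Interpolating between them with a fixed cutoff identifies $\Sigma$ with $U_r$, and the identification tends to a conformal one as $\theta\to0$. In this way we regard $(\pi,t)$ as a map $U_r\to M$, and substitute it for $F|_{U_r}$ when the boundary values agree.

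Suppose two sheets cross transversally over an arc starting at a branch value. To {\it uncross} an initial segment of the arc, cut both sheets along it and reglue the two upper halves to each other, and likewise the two lower halves. This creates a simple branch point over the tip of the segment. As long as the covering remains a disc, we obtain a family of $d$-sheeted graphs. They have the same area and define the same current, so $\cA$ is constant on the family.

The family is continuous in $C^0\cap W^{1,2}$. Indeed, the polynomials vary continuously with their critical values. The heights are continuous selections from one continuous $d$-valued function of $w$, and so are equicontinuous. They vary continuously in $C^1$ away from the arcs, and their Dirichlet integral is constant.

Along an uncrossed segment the lower sheet is a graph $t=\min(f',f'')$. To {\it round} it, subtract $s\chi(w)$ from this sheet, where $\chi\ge0$ is a bump function at an interior point of the segment. If $f'$ and $f''$ have mean curvature $h$, the first variation of $\cA$ reduces to the conormal term along the crease, which is negative. So $\cA$ strictly decreases for small $s\geq0$.

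\begin{lemma}\label{oss}
Let $F$ be an $h$-surface on $U$. If $E((F,0)\oplus\eta)\ge E(F,0)$ for all sufficiently small $\eta$ with compact support in $U$, then $F$ is stable and has no true branch point in $U$.
\end{lemma}

\begin{pf}
Stability follows by using normal variations supported away from the branch points, with their induced conformal structures. At a true branch point, \eqref{hw} gives an arc from $w=0$ over which two sheets cross transversally. Uncrossing a segment splits the $d$-cycle at $0$ into two cycles and adds one simple branch point, so the covering is still a disc. After rounding, $\cA<\cA(F)$. The sheets have slope $O(r)$. Hence, as $r$, $\theta$ and the rounding tend to zero, the new map with its induced conformal structure tends to $(F,0)$ in $\cX$. This contradicts the hypothesis.
\end{pf}

Now consider a true branch point of order two, so that $d=3$. The three differences $f(\omega^{j+1}\z)-f(\omega^j\z)$ add up to zero, so $m\ge4$ is not divisible by $3$. To leading order, the three heights over $w$, less their mean, are the real parts of the vertices of an equilateral triangle. This triangle turns through $2\pi m/3$ as $w$ circles the origin. Thus the sheets cross transversally over $2m$ disjoint arcs $\Gamma_1,\dots,\Gamma_{2m}$, numbered cyclically, which leave $0$ and are transverse to the circles $|w|=const$. The crossings involve the lower two and the upper two sheets alternately.

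Fix $0<b<\theta r^3/2$. Let $F^{(k)}$ be obtained from $F$ by uncrossing $\Gamma_k$ out to $|w|=b$ and rounding slightly near $|w|=b/2$. We take $r$ so small that all the 3-sheeted graphs below stay within $\rho_0/2$ of $F$.

\begin{lemma}\label{connect}
All the maps $F^{(k)}$ lie in one path component of the set of $3$-sheeted graphs with $\cA<\cA(F)$.
\end{lemma}

\begin{pf}
Label the sheets by height, and let $s_1=(12)$, $s_2=(23)$. The monodromy around $0$ is the word $(s_1s_2)^m$. If $\Gamma_k$ and $\Gamma_l$ are both uncrossed, $k<l$, then the $k$-th and $l$-th letters are deleted, and the product becomes $(s_1s_2)^{m-(l-k)}$.

Suppose $l-k\equiv m$ mod $3$. Then the only branch points are the two simple ones over the tips, and the covering is a disc. Starting from $F^{(k)}$, uncross $\Gamma_l$, round it, undo the rounding on $\Gamma_k$, and recross $\Gamma_k$. This joins $F^{(k)}$ to $F^{(l)}$ with $\cA<\cA(F)$.

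If $m\equiv1$, we may take $l-k=1$. If $m\equiv2$, then $m\ge5$, and we may take $l-k=2$ or $5$. In either case all indices are linked.
\end{pf}

Finally, consider Enneper's surface, whose blow-down is a branch point of order two:
$$P_0(z)=\big(\tfrac13z^3-\bar z,\ \Re z^2\big)\in\bC\times\bR.$$

\begin{lemma}\label{enn}
There is a path of maps $P_s:\bC\to\bC\times\bR$, $|s|\le s_*$, continuous in $C^\infty$ and smooth near $s=0$, which equal $P_0$ outside a fixed disc and have the following properties.

{\rm(i)} Over that disc, $\area(P_s)\le\area(P_0)-s^2$.

{\rm(ii)} For $s=\pm s_*$, the $\bC$-component of $P_s$ is an orientation preserving local diffeomorphism except at two points. Near these it is holomorphic, with simple critical points and distinct critical values.
\end{lemma}

\begin{pf}
Let $\chi$ be a cutoff function equal to $1$ on $|z|\le1$ and to $0$ on $|z|\ge2$. We choose $S$ large, and then $T$ large depending on $S$. For real $s$ with $|s|\le S$, the harmonic maps
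$$X_s(z)=\big(\tfrac13z^3-sz-\bar z,\ \Re z^2-2s\big)$$
satisfy
$$X_s(z+s/z)=P_0(z)+Z_s(z),\qquad Z_s=\big(\tfrac13s^3z^{-3}-s\bar z^{-1},\ s^2\Re z^{-2}\big).$$
Put
$$\Phi_s=z+(1-\chi(2z/T))\,s/z,\qquad W_s=(1-\chi(z/T))Z_s,\qquad P_s=X_s\circ\Phi_s-W_s.$$
Then $\Phi_s$ is a diffeomorphism, conformal on the support of $W_s$, and $P_s=P_0$ for $|z|\ge2T$.

For $\varrho\geq2T$, the area of $P_s$ over $|z|\le\varrho$ is at most the Dirichlet integral of $P_s\circ\Phi_s^{-1}$ over the image of this disc. Since $X_s$ is harmonic and $P_0$ is conformal, Green's formula shows that this integral exceeds the area of $P_0$ by
$$\tfrac12\oint\big(P_0\cdot\partial_rZ_s-Z_s\cdot\partial_rP_0\big)-\tfrac12\oint Z_s\cdot\partial_rZ_s+\tfrac12\int_{|z|\le\varrho}|dW_s|^2.$$
The sum is independent of $\varrho$. The $\bC$-components of $P_0$ and $Z_s$ have no Fourier mode in common, so the first term comes from the heights alone and equals $-2\pi s^2$. The second term tends to $0$ as $\varrho\to\infty$, and the third is at most $C(S)s^2T^{-2}$. Hence the excess is at most $-\pi s^2$.

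Continue the path from $s=\pm S$ to $s=\pm(S+1)=\pm s_*$ by adding $(\sigma\chi(z/2\sqrt S)\,\bar z,0)$, $0\le\sigma\le1$. On the support of this term $\Phi_s$ is the identity and $P_{\pm S}$ is harmonic. So the Dirichlet integral increases by at most $C_0S$, with $C_0$ absolute. This gives (i) for $S$ large.

At the endpoints, in the coordinate given by $\Phi_{\pm S}$, the $\bC$-component equals $\frac13z^3\mp Sz$ for $|z|\le2\sqrt S$. Elsewhere its differential is within an absolute constant of $(z^2\mp S)dz$, and $|z^2\mp S|\ge3S$. This gives (ii).
\end{pf}

\section{Mountain Passes}

In this section we produce spheres without true branch points for generic data. They have an additional property, which will be needed to pass to the limit.

\medskip

{\it Definition}. An $h$-sphere $F$ is {\it separating} if the following holds. Whenever $F_s$ is a smooth variation of $F$, supported away from the branch points, with $\frac{d^2}{ds^2}\cA(F_s)<0$ at $s=0$, the maps $F_s$ and $F_{-s}$, for small $s>0$, cannot be joined in $\cN(F)\cap\{\cA<\cA(F)\}$.

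\medskip

A stable sphere is trivially separating. A separating sphere has index at most one, since a circle in a two-dimensional negative space of \eqref{Q} would give such a path.

We begin with a compactness lemma, proved by the concentration-compactness method of Lions.

\begin{lemma}\label{ps}
There is $\e_0>0$ with the following property. Let $U\subset\bC$ be open, and let $v_j\in C^0\cap W^{1,2}(U,M)$ have bounded energy. Suppose the norm of $dE$ at $(v_j,0)$, on variations with compact support in $U$, tends to zero. Then a subsequence converges weakly to a smooth weakly conformal solution $F$ of \eqref{eq}. The convergence is strong in $W^{1,2}_{loc}$ away from finitely many points, at each of which energy at least $\e_0$ concentrates.
\end{lemma}

\begin{pf}
Varying $\mu$ gives $\partial_zv_j\cdot\partial_zv_j\to0$ in $L^1$. Write \eqref{eq} in $\bR^n$ as $\Delta F=\mathcal Q(F)(dF,dF)$. Varying $v$ and using the Hahn--Banach theorem gives
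$$\Delta v_j=\mathcal Q(v_j)(dv_j,dv_j)+\alpha_j+\dv\beta_j,$$
where the measures $\alpha_j$ tend to $0$ in mass and $\beta_j\to0$ in $L^2$. Let $F$ be the weak limit and $e_j=v_j-F$. Let $\sigma$ and $\sigma'$ be the limits of the measures $\frac12|dv_j|^2$ and $\frac12|de_j|^2$. Then $|\Delta F|\le C\sigma$.

Fix $0\le\chi\in C_c^\infty(U)$. Since $e_j\to0$ in $L^2_{loc}$, $\Delta(\chi e_j)$ is the sum of a measure $\kappa_j$, with $\limsup\|\kappa_j\|\le C\int\chi\,d\sigma$, and the divergence of a field tending to $0$ in $L^2$. So, with $G$ the fundamental solution of $\Delta$,
\begin{equation}\label{rep}
d(\chi e_j)=dG*\kappa_j+o(1)\quad\text{in }L^2.
\end{equation}
Convolution with $dG$ is compact from measures to $L^1_{loc}$, so $de_j\to0$ locally in measure. Hence $F$ is weakly conformal and $|dF||de_j|\to0$ in $L^1_{loc}$. It follows that $\sigma=\sigma'+\frac12|dF|^2$ and that $\partial_ze_j\cdot\partial_ze_j\to0$ in $L^1_{loc}$. The last fact gives $\area(\chi e_j)\to\int\chi^2d\sigma'$.

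The integral $\int_\bC|dG(z-p)\wedge dG(z-p')|$ is finite. By scaling it has the same value for all $p\ne p'$, and it vanishes for $p=p'$. Therefore \eqref{rep} gives $\area(\chi e_j)\le C\|\kappa_j\|^2+o(1)$. We conclude that $\sigma'(K)\le C\sigma(K)^2$ for compact, and hence for Borel, sets $K$. By subdivision, $\sigma'$ is carried by the atoms of $\sigma$, and each atom has mass at least $1/C$. Away from the atoms the convergence is strong, so $F$ solves \eqref{eq} there, and the atoms are removable.
\end{pf}

We take $\e_0$ small enough for the interior estimates for \eqref{eq} to apply. The next lemma says that all maps near a true branch point can be lowered by a definite amount, without first rising to the critical level.

\begin{lemma}\label{descent}
Let $F$ be an $h$-sphere which is unstable in the open set $U$, or has a true branch point there. Suppose $x_j=(v_j,\mu_j)\in\{E<c\}$, $E(x_j)\to c$, $v_j\to F$ in $W^{1,2}(U)$, and $\|\mu_j\|_\infty\to0$. Then there is $\e>0$ such that, for large $j$, $x_j$ is joined to $\{E<c-\e\}$ by a path in $\{E<c\}$ supported in $U$.
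\end{lemma}

\begin{pf}
In the unstable case, take a variation $F_s$ with negative second variation, supported in $U$ away from the branch points. Let $\eta_s=(F_s-F,\mu_s)$, where $\mu_s$ is the induced conformal structure. By (b), $s\mapsto E(x_j\oplus\eta_s)$ is uniformly concave on a fixed interval $[-s_0,s_0]$. So it decreases, by a definite amount, on one of the two halves.

Now let $p\in U$ be a true branch point. Choose $a<\min(a_0,\e_0)$ with $Ca^{3/2}\le a/4$ in (c). Choose a small coordinate disc $\bD\Subset U$ centered at $p$, on which $F$ has energy less than $a/4$, and such that $F\ne F(p)$ on $\overline\bD\setminus\{p\}$. Suppose the lemma fails. Then, along a subsequence,
\begin{equation}\label{stuck}
E\ge c-o(1)\ \text{ on all paths in $\{E<c\}$ which start at $x_j$ and are supported in $\bD$.}
\end{equation}
By (c) and continuity, the energy in $\bD$ stays below $a$ on these paths. By Fubini's theorem, there is a smaller concentric disc $\bD'$ such that $v_j\to F$ uniformly on $\partial\bD'$. Put $\Omega=\bD\setminus\overline{\bD'}$. Let $Z_j$ be the set of points reached from $x_j$ by paths in $\{E<c\}$ supported in $\bD'$. For $y=(v,\mu)\in Z_j$, let $\sigma_y:(\bD,\mu)\to\bD$ be a conformal homeomorphism fixing $0$, and put $\tilde y=v\circ\sigma_y^{-1}$.

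\smallskip

{\it Claim. For any $y_j\in Z_j$, a subsequence of $\tilde y_j$ converges in $W^{1,2}_{loc}(\bD)$ to an $h$-surface $F'$ with a true branch point $p'$, and a fixed disc about $p'$ lies in $\sigma_{y_j}(\bD')$.}

\smallskip

By \eqref{stuck} and the bound on second derivatives in (b), $dE(y_j)\to0$ on variations supported in $\bD$. So Lemma \ref{ps} gives strong local convergence to a solution $F'$. The maps $\sigma_j=\sigma_{y_j}$ are $(1+o(1))$-quasiconformal on $\Omega$. After reflection in the unit circle they are injective, omit $0$ and $\infty$, and preserve that circle. Hence they subconverge on $\Omega$ to a conformal embedding $\sigma$, and $F'\circ\sigma=F$ on $\Omega$.

Write $F=F^0\circ\phi$. By Lemma \ref{factor}, $F'=F^0\circ\psi$, with $\psi\circ\sigma=\phi$ on $\Omega$. Thus $\psi$ winds positively around $\phi(p)$ along the image under $\sigma$ of a concentric circle in $\Omega$. By the argument principle, $\psi(p')=\phi(p)$ for some $p'\in\bD$, and $p'$ is a true branch point of $F'$.

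Let $\chi$ be a smooth function on $M$, equal to $1$ near $F(p)$ and to $0$ near $F(\overline\Omega)$. Let $\chi_j$ be equal to $\chi(\tilde y_j)$ on $\sigma_j(\overline\Omega)$ and to zero elsewhere. It is continuous by the choice of $\bD'$. Its Dirichlet integral tends to zero, since $v_j\to F$ in $W^{1,2}(\Omega)$. It tends to zero in measure on $\sigma(\Omega)$, and so $\chi_j\to0$ in $W^{1,2}(\bD)$. On the other hand, $\chi(\tilde y_j)\to1$ in $W^{1,2}$ near $p'$. On a suitable small circle about $p'$, both limits are uniform along a subsequence. This circle therefore misses $\sigma_j(\overline\Omega)$. So does its interior, because $\sigma_j(\overline\Omega)$ is connected and contains $\partial\bD$. This proves the claim.

For each $j$, let $y_{j,l}$ be a minimizing sequence for $E$ in $Z_j$. We may assume that, as $l\to\infty$, $\tilde y_{j,l}$ converges in $L^2$ to a map $F_j$, and $\sigma_{y_{j,l}}(\overline\Omega)$ converges in the Hausdorff sense. Apply the claim to $y_{j,l(j)}$, with $l(j)$ so large that both are within $1/j$ of their limits. We find that $F_j\to F'$ in $L^2$. We also find a fixed disc $U'$ about $p'$ which, for each large $j$, lies in $\sigma_{y_{j,l}}(\bD')$ for all large $l$.

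Fix $j$. Since $\inf_{Z_j}E<c$, all variations of $\tilde y_{j,l}$ supported in $U'$, of norm less than some $\delta_j>0$ independent of $l$, remain in $Z_j$. They therefore lower $E$ by at most $o(1)$ as $l\to\infty$. By Lemma \ref{ps} and (b), $F_j$ is a conformal solution on $U'$ satisfying the hypothesis of Lemma \ref{oss}. It is non-constant for large $j$, and so it is stable and has no true branch point in $U'$. The energies are small, so $F_j\to F'$ smoothly near $p'$. This contradicts Lemma \ref{closed}.
\end{pf}

Now suppose $\pi_3(M)\ne0$. A non-zero class is represented by a loop of maps $S^2\to M$ based at a constant. It lifts to a path in $\cX$ from the base point $x_-$ to a point $x_+$. Reversing the loop if necessary, we have $V(x_+)\ge0$. There is $a_1>0$ such that every path from $x_-$ to $x_+$ contains a map of area at least $a_1$; this is the positivity of the width of a non-trivial class, cf.~\cite[\S1]{CM}. For $\lambda>0$, set
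\begin{equation}\label{width}
c(\lambda)=\inf_\gamma\max_\gamma\,(\lambda D-V),
\end{equation}
the infimum being taken over these paths. The function $c(\lambda)$ is non-decreasing, and is positive by (c).

\begin{proposition}\label{mp}
Suppose $c$ is differentiable at $\lambda$, and all branch points of prime $(h/\lambda)$-spheres are simple. Then there is a separating $(h/\lambda)$-sphere with no true branch points and with area at most $c'(\lambda)+1$.
\end{proposition}

The proof uses Struwe's monotonicity trick \cite{St}, as in \cite{CZ}, and locates the critical point in the manner of Hofer \cite{Ho} and Ghoussoub--Preiss \cite{GP}. The use of two deformations with disjoint supports goes back to Almgren and Pitts \cite{Pi}.

\medskip

\begin{pf}
Replacing $h$ by $h/\lambda$, we may take $\lambda=1$. Write $c=c(1)$. By Lemmas \ref{parity} and \ref{factor},
\begin{equation}\label{two}
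\text{an $h$-sphere with a true branch point has at least two of them.}
\end{equation}

{\it Step 1. A Palais--Smale sequence.} Choose paths $\gamma_j$ on which $E+D/j\le c(1+1/j)+1/j$. Then $\max_{\gamma_j}E\to c$, and at points $y\in\gamma_j$ with $E(y)\ge c$,
\begin{equation}\label{Dbd}
a/2\le D(y)\le c'(1)+1+o(1).
\end{equation}
Here $a\le\min(a_0,a_1)$ is fixed with $Ca^{3/2}\le a/4$. The upper bound is immediate. If the lower bound failed, follow $\gamma_j$ from $y$ until the area first equals $a$. At that point $E\ge c+a/4$ by (c), which is impossible for large $j$.

Let $\cC^0$ be the component of $\{E<c\}$ containing $x_-$, and let $\cC^1\ni x_+$ be the union of the other components. The set $\mathcal S$ of points equidistant from $\cC^0$ and $\cC^1$ lies in $\{E\ge c\}$ and meets every path from $x_-$ to $x_+$. Put
$$\delta_j=\big(\max_{\gamma_j}E-c+1/j\big)^{1/2},\qquad K_j=\{y\in\gamma_j:E(y)\ge c,\ \dist(y,\mathcal S)\le\delta_j\}.$$
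There is a point $x_j$ within $2\delta_j$ of $K_j$ with $\|dE(x_j)\|\le2\delta_j$. Otherwise there would be a pseudo-gradient field of norm at most one, supported in that neighborhood, which never increases $E$ and decreases it at rate $\delta_j$ within $\delta_j$ of $K_j$. Flow $\gamma_j$ along this field for time $\delta_j$. A point where the new path meets $\mathcal S$ must come from $K_j$, and so has $E<c$, a contradiction.

Thus $E(x_j)\to c$, $dE(x_j)\to0$, and \eqref{Dbd} holds for $x_j$ up to $o(1)$. Since $\dist(x_j,\mathcal S)\to0$, we may assume that either
\begin{equation}\label{alt}
\dist(x_j,\{E<c\})\ge\delta>0,\qquad\text{or}\qquad\dist(x_j,\cC^0)+\dist(x_j,\cC^1)\to0.
\end{equation}

{\it Step 2. Limits.} Choose conformal coordinates so that $x_j=(v_j,0)$. If $v_j$ does not subconverge strongly on $S^2$, energy concentrates. Dilate a smallest round disc carrying energy $\e_0/2$ to unit size. By Lemma \ref{ps}, the new sequence converges in $W^{1,2}_{loc}(\bC)$ to an $h$-sphere. If the convergence is still not strong on $S^2$, then energy concentrates at $\infty$, and we repeat the construction once, with discs shrinking to $\infty$. So one of the following holds.

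(I) In suitable coordinates, $v_j$ converges in $W^{1,2}(S^2)$ to an $h$-sphere $F$.

(II) There are two sequences of conformal charts $\bC\to S^2$, in which $v_j$ converges in $W^{1,2}_{loc}(\bC)$ to $h$-spheres $F$ and $F'$. The images of any compact set under the two charts are disjoint for large $j$.

All these spheres satisfy the area bound. In the first case of \eqref{alt}, (b) and Lemma \ref{oss} show that $F$ is stable and has no true branch point in $\bC$. By \eqref{two} it has none at all, and we are done. So assume there are points $x_j^0\in\cC^0$ and $x_j^1\in\cC^1$ at distance $o(1)$ from $x_j$. They have the same limits as $x_j$.

\smallskip

{\it Step 3. Two descents are impossible.} Suppose that Lemma \ref{descent} applies on two sets $U^0$ and $U^1$, which have disjoint closures in case (I), or are bounded sets in the two charts in case (II). Let $\alpha^k$ be the resulting path from $x_j^k$, supported in $U^k$. Interpolating with a fixed cutoff function gives a point $\hat x_j$ which agrees with $x^k_j$ on $U^k$, and is joined to $x_j^k$ by a path of length $o(1)$ that is constant on $U^k$.

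Start at $x_j^0$ and perform the following deformations in turn: run $\alpha^0$; change $x_j^0$ to $\hat x_j$ outside $U^0$; run $\alpha^1$; reverse $\alpha^0$; change $\hat x_j$ to $x_j^1$ outside $U^1$; reverse $\alpha^1$. Deformations with disjoint supports commute, and their effects on $E$ add. So this path ends at the point $x_j^1$ of $\cX$. On the first and last stages $E<c$. On the other four, one descent is complete and $E\le c-\e+o(1)$. This joins $\cC^0$ to $\cC^1$ in $\{E<c\}$, which is absurd.

In case (II), it follows from this and \eqref{two} that one of $F$, $F'$ is stable and has no true branch points, and we are done. In case (I), it follows that $F$ has no true branch points.

\smallskip

{\it Step 4. In case {\rm(I)}, $F$ is separating.} Suppose a variation $F_s$ violates the definition, and let $\eta_s$ be as in Lemma \ref{descent}. By concavity, each $x_j^k$ is joined in $\{E<c\}$ to one of the points $x_j^k\oplus\eta_{\pm s_0}$, where $E\le c-\e$. It is therefore joined to the nearby point $x_j\oplus\eta_{\pm s_0}$. By assumption and (a), there is a path of variations $\eta$ from $\eta_{s_0}$ to $\eta_{-s_0}$ along which $E((F,0)\oplus\eta)<E(F,0)$. By (b), the path $x_j\oplus\eta$ lies in $\{E<c\}$ for large $j$. This again joins $\cC^0$ to $\cC^1$.
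\end{pf}

\section{Compactness}

A sphere given by Proposition \ref{mp} has the form $F^0\circ\phi$, where $F^0$ is an immersion. We now show that such immersions yield an immersion in the limit. The starting point is Hersch's balancing argument \cite{He}, used here with a cutoff function; compare \cite[\S5]{CZ}.

\begin{proposition}\label{hersch}
Let $F^0$ be an immersed $h$-sphere, and suppose $F^0\circ\phi$ has index at most one, where $\phi$ is holomorphic of degree $d\geq1$. Then $F^0$ has index at most one, and for every smooth function $\chi\ge0$ on it,
\begin{equation}\label{qchi}
\int q\chi^2\le\frac{8\pi}d+\int|d\chi|^2.
\end{equation}
Moreover,
\begin{equation}\label{24}
\int\big(R_g+\tfrac32h^2-2|\nabla h|\big)\le24\pi.
\end{equation}
\end{proposition}

\begin{pf}
The first claim follows by lifting test functions. Let $\tilde\chi=\chi\circ\phi$, and let $f_1>0$ be a first eigenfunction of \eqref{Q} for $F^0\circ\phi$, with respect to the round metric. There is a conformal diffeomorphism $\Psi:S^2\to S^2\subset\bR^3$ such that the three functions $\tilde\chi\Psi_k$ are orthogonal to $f_1$. The form \eqref{Q} is non-negative on each of them. Summing, and using $|\Psi|=1$ and $\int|d\Psi|^2=8\pi$, gives
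$$d\int q\chi^2\le d\int|d\chi|^2+8\pi\max\chi^2.$$
This is \eqref{qchi} under the normalization $\chi\le1$, which is understood in \eqref{qchi} and in all that follows.

If $K$ is the Gauss curvature, the Gauss equation gives
\begin{equation}\label{gauss}
q=\tfrac12\big(R_g+h^2+|A|^2\big)+N(h)-K=R_g-\Ric(N,N)+h^2+N(h)-2K.
\end{equation}
Take $\chi=1$, and use $|A|^2\ge\frac12h^2$ and $\int K=4\pi$. This gives \eqref{24}.
\end{pf}

\begin{proposition}\label{noenn}
Suppose $h_i\to h$ smoothly, and immersed $h_i$-spheres $F_i$ converge smoothly to an $h$-sphere $F$ with a true branch point of order two. Then $F_i$ is not separating for large $i$.
\end{proposition}

\begin{pf}
It suffices to prove this along a subsequence. We use the coordinates \eqref{nf}, and write $\cA_i$ for the functional of $h_i$.

\smallskip

{\it Step 1. The blow-up is Enneper's surface.} Let $\rho_i>0$ be the minimum of $|dF_i|^{1/2}+|d^2F_i|$ on $\overline U_r$, attained at $z_i$. Then $\rho_i\to0$ and $z_i\to0$. By Taylor's theorem, the maps
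$$\rho_i^{-3}\big(F_i(z_i+\rho_iz)-F_i(z_i)\big)$$
subconverge smoothly on compact sets to a cubic polynomial $P=(w,t)$ with leading term $(z^3,0)$. It is harmonic and weakly conformal, and $|dP|^{1/2}+|d^2P|\ge1$ everywhere.

In the relation $w_z\bar w_z+t_z^2=0$, the polynomial $w_z$ is quadratic and $t_z$ is at most linear, so $\bar w_z$ is constant. If it were zero, then $t_z=0$, and $P$ would have two simple branch points or one of order two. The first is excluded by Lemma \ref{parity} and the second by the normalization. Hence $w_z=3(z-z_0)^2$ and $t_z=\beta(z-z_0)$ with $\beta\neq0$. So $P=P_0$, up to an affine change of $z$ and a similarity preserving the splitting $\bC\times\bR$.

Taylor's theorem also gives
$$\big|dF_i(z_i+z)-d(z^3,0)\big|\le C\big(\rho_i^2+\rho_i|z|+|z|^3\big)+o(1)|z|^2.$$
For $r$ small, the $w$-component of $F_i$ is therefore an orientation preserving local diffeomorphism on $U_r\cap\{|z-z_i|\ge C'\rho_i\}$.

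\smallskip

{\it Step 2. Descent to a $3$-sheeted graph.} Add $P_s-P_0$, from Lemma \ref{enn}, to the rescaled map, and scale back. This gives a path $F_{i,s}$ through $F_i$. After rescaling, $\cA_i(F_{i,s})-\cA_i(F_i)$ converges to $\area(P_s)-\area(P_0)$, uniformly in $s$ and in $C^2$ near $s=0$. Its derivative at $0$ vanishes. So for large $i$ its second derivative at $0$ is negative, and it is negative for all $s\ne0$. It remains to join the two endpoints in $\cN(F_i)\cap\{\cA_i<\cA_i(F_i)\}$. We treat either endpoint in the same way.

By a change which is $o(1)$ in the rescaled picture, make the map equal to $P_{\pm s_*}$ near the two critical points. By a reparametrization tending to the identity, make its $w$-component equal to $\z^3$ on $\theta r^3\le|\z|^3\le r^3$. By Step 1 and Lemma \ref{enn}(ii), the $w$-component is now a 3-fold covering $U_r\to B$ with two simple branch points. The branch values are distinct and tend to $0$.

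Thus we have a 3-sheeted graph. Its given parametrization differs from the one fixed in Section 2 by a compactly supported $C^1$ diffeomorphism of $U_r$. Alexander's isotopy, which is uniformly bi-Lipschitz, joins the two without changing $\cA_i$.

\smallskip

{\it Step 3. Moving a branch point out.} Perturb the height, by an arbitrarily small amount for each fixed $i$, so that the sheets are in general position over $|w|\le2b$. The set over which two sheets meet is then a finite graph, possibly together with some circles. It has a vertex of valence one at each branch value, and of valence six under each triple point.

Uncross the edge leaving one of the branch values, so that this branch value travels along the edge. Suppose it arrives under a triple point. The monodromy there is a transposition. Follow the two sheets which it interchanges once around the vertex. They return in the opposite order of height, so they cross each other over some edge not yet uncrossed. Uncrossing that edge makes the monodromy at the vertex trivial, and the branch value travels on. (This is the exchange property of the symmetric group.)

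No edge is used twice. The moving branch value cannot arrive at the other one: the covering would then be unbranched, whereas its boundary monodromy is a 3-cycle. So after finitely many steps it reaches $|w|=b$, where we stop. Throughout, the covering has two simple branch points and so is a disc, and $\cA_i$ is constant.

For any fixed $b'>0$, the sheets over $b'\le|w|\le2b$, before uncrossing, converge in $C^1$ to those of $F$. For large $i$, the edges there are $2m$ arcs close to the $\Gamma_k$, and exactly one of them has been uncrossed. We may assume that its label $k$ is independent of $i$. Round it as in the definition of $F^{(k)}$. By the $C^1$ convergence, $\cA_i$ decreases during the rounding.

The resulting maps converge to $F^{(k)}$ in $C^0\cap W^{1,2}$. Indeed, the branch values and the covering polynomials converge, and the heights converge over $|w|\ge b'$. Over $|w|\le b'$, the heights and their Dirichlet integrals are arbitrarily small when $b'$ is small and $i$ is large. Here we use that the $w$-component in Step 2 is quasiregular, uniformly in $i$.

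So the two endpoints are joined, below the level $\cA_i(F_i)$, to maps converging to $F^{(k)}$ and $F^{(l)}$ for some $k,l$. By Lemma \ref{connect}, these limits are joined by a path on which $\cA<\cA(F)$. For large $i$, a fixed neighborhood of this compact path lies in $\cN(F_i)\cap\{\cA_i<\cA_i(F_i)\}$. This completes the proof.
\end{pf}

\begin{theorem}\label{compact}
Suppose $h_i\to h>0$ smoothly. Let $F_i^0\circ\phi_i$ be separating $h_i$-spheres, where the $F_i^0$ are immersions with $\limsup\area(F_i^0)\le\Lambda<\infty$. Then there is an immersed $h$-sphere with index at most one and area at most $\Lambda$.
\end{theorem}

\begin{pf}
By \eqref{qchi} with $\chi=1$, the integrals $\int|A|^2$ of the $F_i^0$ are bounded. Their diameters are bounded below, by the maximum principle. The compactness theorem of Mondino and Rivi\`ere \cite{MR} therefore gives finitely many branched spheres $G_1,\dots,G_J$, $J\geq1$, with the following properties. After suitable M\"obius reparametrizations, $F_i^0$ converges to $G_k$ weakly in $W^{2,2}_{loc}$ away from a finite set. The regions corresponding to different $k$ are asymptotically disjoint, and
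\begin{equation}\label{ident}
\area(F_i^0)\to\sum_k\area(G_k).
\end{equation}
By \eqref{eq} the convergence is smooth away from the finite sets, and each $G_k$ is an $h$-sphere of index at most one. Let $b_k$ be its total branching order. We must show that some $b_k$ vanishes. Suppose not, so that $b_k\ge2$ for all $k$, by Lemma \ref{parity}.

On each $G_k$ choose a logarithmic cutoff function with values in $[0,1]$ and small Dirichlet integral. We take it equal to $1$ near the exceptional points and the branch points, and supported in small discs about them. Transfer these functions to $F_i^0$ and extend by $1$, obtaining $\chi_i$. Let $i\to\infty$, and then let the discs and the Dirichlet integrals shrink to zero. In this limit $\int\chi_i^2\to0$ by \eqref{ident}, while the Gauss--Bonnet theorem gives
$$\int K\chi_i^2=4\pi-\int K(1-\chi_i^2)\ \longrightarrow\ 4\pi-\sum_k(4\pi+2\pi b_k).$$
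By \eqref{gauss}, $q+2K$ is uniformly bounded. Hence \eqref{qchi} yields
$$\sum_k(2+b_k)\le2+\liminf_i\frac2{\deg\phi_i}.$$
This forces $J=1$, $b_1=2$, and $\deg\phi_i=1$ for large $i$. In particular the immersions $F_i^0$ are themselves separating. By \eqref{ident} no energy concentrates, so they converge to $G_1$ smoothly on $S^2$.

By Lemma \ref{parity}, $G_1$ has a single branch point, of order two. A rational map of degree at least two has at least two critical points. So $G_1$ is prime, and the branch point is true. This contradicts Proposition \ref{noenn}.
\end{pf}

\noindent{\bf Proof of Theorem \ref{main}:} We argue for a general $h>0$. Choose $Y_i\to0$ as in Proposition \ref{generic}, and let $c_i$ be the function \eqref{width} for $h_{Y_i}$. By Stokes' theorem, replacing $h$ by $h_{Y_i}$ changes $V(v)$ by at most $\sup|Y_i|\area(v)$. So the endpoints $x_\pm$ may be kept fixed, and with $\delta_i=\sup|Y_i|+1/i$,
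$$c(\lambda-\delta_i)\le c_i(\lambda)\le c(\lambda+\delta_i)\qquad(\lambda>\delta_i).$$

The monotone function $c$ is differentiable at almost every $\lambda$. For such $\lambda$ and large $i$,
$$c_i(\lambda+\delta_i)-c_i(\lambda)\le c(\lambda+2\delta_i)-c(\lambda-\delta_i)\le(3c'(\lambda)+1)\delta_i.$$
Since $c_i$ is monotone, there is $\lambda_i\in[\lambda,\lambda+\delta_i]$ at which $c_i'$ exists and is at most $3c'(\lambda)+1$. Proposition \ref{mp} gives separating $(h_{Y_i}/\lambda_i)$-spheres of bounded area without true branch points. By Lemma \ref{factor} and Theorem \ref{compact}, there is an immersed $(h/\lambda)$-sphere of index at most one. Taking $h=1$ proves (i).

Next suppose $R_g+\frac32h^2-2|\nabla h|>0$. Choose any $\lambda_i\to1$ at which $c_i$ is differentiable, and apply Proposition \ref{mp}. This time the areas of the underlying immersions are bounded by \eqref{24}, and Theorem \ref{compact} gives an immersed $h$-sphere of index at most one with the same bound. Taking $h=H$ proves (ii). \qed

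\medskip

\noindent{\bf Proof of Corollary \ref{cor}:} If $\pi_3(M)\ne0$, apply Theorem \ref{main}(ii). The universal cover of a closed 3-manifold is homotopy equivalent to $S^3$ or to a possibly trivial wedge of 2-spheres. So if $\pi_3(M)=0$, then $M$ is aspherical. A closed aspherical 3-manifold with $R_g\ge0$ is flat \cite{GrL}, and a round sphere in its universal cover $\bR^3$ projects to the required immersion. \qed

\section{Generalizations}

The proof above did not require $h$ to be constant. Also, the hypothesis $\pi_3(M)\neq0$ served only to provide the endpoint $x_+$. This leads to the following statement, which includes aspherical manifolds.

\begin{theorem}
Let $(M,g)$ be a closed oriented Riemannian $3$-manifold, and let $h>0$ be smooth. Suppose that $\pi_3(M)\ne0$, or that some smooth map $u$ from the closed $3$-ball to $M$ satisfies
$$\area(u|_{S^2})<\int u^*(h\,dvol).$$
Then for almost every $\lambda\in(0,1)$ there is an immersed sphere with mean curvature $h/\lambda$ and index at most one. If in addition $R_g+\frac32h^2>2|\nabla h|$, there is one with mean curvature $h$.
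\end{theorem}

\begin{pf}
The first case was proved in Section 4. In the second, $u$ determines a point of $\cM$ with $\cA<0$, and hence a point $x_+\in\cX$ with $E(x_+)<0$. Then $\lambda D-V$ is negative at $x_+$ for $\lambda\le1$, and remains so under small changes of $\lambda$ and $Y$. Since $V(x_+)>0$, (c) shows that every path from $x_-$ to $x_+$ contains a map of area at least some $a_1>0$. These are the only properties of $x_+$ that were used.
\end{pf}

Two questions are left open by this work. One is whether the spheres in Theorem \ref{main} can be chosen to bound immersed balls, as they do in homogeneous 3-spheres \cite{MMPR}. The other is whether the condition $R_g+\frac32H^2>0$ alone suffices when $M$ is aspherical. That condition would be sharp, since a hyperbolic 3-manifold contains no immersed sphere of constant mean curvature $H\in[0,2]$.

\end{document}
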